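\documentclass[12pt]{article}

\usepackage{indentfirst}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newenvironment{pf}{\noindent{\bf Proof.}}{\enspace\vrule height5pt depth0pt width5pt\par\bigskip}

\def\C{{\mathcal C}}
\def\D{{\mathcal D}}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}
\title{The clustered chromatic number of minor-closed families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Norin, Scott, Seymour and Wood conjectured a formula for the number of colors needed to color the graphs of a minor-closed family with monochromatic components of bounded size: the only obstructions should be certain explicit graphs of bounded tree-width, built recursively from stars and paths.
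We prove their conjecture.
This determines the clustered chromatic number of every minor-closed family, where the best general bound in the literature was within a factor of three.

The proof removes vertex sets of bounded size one at a time, and replaces each of them by limits on the number of colors that may appear on its neighbors.
The edges that these limits do not control form a subgraph of bounded maximum degree, which is treated separately.
\end{abstract}

\section{Introduction}

Graphs in this paper are simple, and they are finite unless we say otherwise.
A coloring of the vertices of a graph has {\it clustering $\eta$} if no monochromatic component has more than $\eta$ vertices.
The {\it clustered chromatic number} $\chi_*(\C)$ of a family $\C$ of graphs is the least $k$ such that, for some $\eta$, all members of $\C$ have $k$-colorings with clustering $\eta$.
See \cite{survey} for a survey.

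Much of the interest in this parameter comes from Hadwiger's conjecture \cite{h} that graphs with no $K_{t+1}$-minor have proper $t$-colorings, to which a counterexample was announced recently \cite{openai}.
The clustered version is true.
After a long series of improvements, including \cite{km,ekkos,lo,dn,lw}, Dujmovi\'c, Esperet, Morin and Wood \cite{demw} proved that these graphs have clustered chromatic number $t$.
They also showed that the value is $s+1$ when $K_{s,t}$ is excluded and $t\geq\max\{s,3\}$.

Norin, Scott, Seymour and Wood \cite{nssw} proposed an answer for all minor-closed families at once.
A {\it word} is a finite sequence of $1$'s and $2$'s, and the {\it weight} $\lvert w\rvert$ of a word $w$ is the sum of its letters.
For an integer $c\geq2$, define graphs $\Gamma_{w,c}$ as follows.
\begin{itemize}
\item If $w$ is empty, then $\Gamma_{w,c}$ has no vertices.
\item $\Gamma_{1w,c}$ consists of $c$ disjoint copies of $\Gamma_{w,c}$ and one more vertex adjacent to all others.
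\item $\Gamma_{2w,c}$ consists of a path on $c$ vertices and, for each edge of the path, $c$ new copies of $\Gamma_{w,c}$ whose vertices are all adjacent to both ends of that edge.
\end{itemize}
So $\Gamma_{11,c}$ is a star and $\Gamma_{2,c}$ is a path.
In general $\Gamma_{w,c}$ is chordal with clique number $\lvert w\rvert$.

If $c>2\eta$, then a coloring of $\Gamma_{w,c}$ with clustering $\eta$ uses at least $\lvert w\rvert$ colors.
This follows by induction.
In $\Gamma_{1w,c}$, some copy of $\Gamma_{w,c}$ misses the color of the dominating vertex.
In $\Gamma_{2w,c}$, some edge of the path receives two colors, and some copy attached to that edge misses both.

For a minor-closed family $\C$, let $\lambda(\C)$ be the largest weight of a word $w$ such that $\Gamma_{w,c}\in\C$ for every $c$.
We always assume that $\C$ contains $K_1$ and does not contain all graphs, so $\lambda(\C)$ is a positive integer.
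We have just seen that $\chi_*(\C)\geq\lambda(\C)$.

\begin{conjecture}[\cite{nssw}] \label{conj}
$\chi_*(\C)=\lambda(\C)$ for every minor-closed family $\C$.
\end{conjecture}

In \cite{nssw} the obstructions are generated from a star or a path by three operations: adding a dominating vertex to many copies, joining each largest clique to a new large stable set, and joining each largest clique to a new long path.
These amount to writing $1$ at the front of a word, and $1$ or $2$ at its end.
So the two formulations differ only in the choice of size parameters.

The conjecture was proved in \cite{nssw} for $\lambda(\C)\leq2$, and the theorems of \cite{demw} confirm it for the families mentioned above.
For general families, \cite{nssw} gives an upper bound exponential in $\lambda(\C)$.
Liu \cite{l_def} determined the defective chromatic number of every minor-closed family.
Together with a theorem of Liu and Oum \cite{lo}, his result gives $\chi_*(\C)\leq3\lambda(\C)$, and the factor drops to $2$ for families of bounded tree-width.
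Our main result is that the lower bound is exact.

\begin{theorem} \label{main}
$\chi_*(\C)=\lambda(\C)$ for every minor-closed family $\C$.
\end{theorem}

We prove it in the following form.

\begin{theorem} \label{finite}
For all integers $k\geq1$ and $c\geq2$ there exists an integer $\eta$ such that every graph either has a $k$-coloring with clustering $\eta$, or contains $\Gamma_{w,c}$ as a minor for some word $w$ of weight $k+1$.
\end{theorem}

\begin{corollary} \label{cor}
\begin{enumerate}
\item Every minor-closed family $\C$ has a subfamily of tree-width $\chi_*(\C)-1$ with the same clustered chromatic number.
\item Let $H$ be a graph with at least two vertices. The clustered chromatic number of the $H$-minor free graphs is the least $k$ such that, for every word $w$ of weight $k+1$, $H$ is a minor of $\Gamma_{w,c}$ for some $c$.
\end{enumerate}
\end{corollary}

Our strategy has a parallel in Liu's work on immersions \cite{l_imm}.
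There a clustered coloring problem is moved to the torsos of a decomposition.
Whatever lies beyond a small cut is represented by a peripheral vertex, and what remains to be colored has essentially bounded degree.
For vertex cuts that reduction needs bounded maximum degree, and Liu points out that it is false otherwise.
In our proof, a removed part leaves behind {\it demands}, each of which limits the number of colors on a set of remaining vertices and is justified by copies of some $\Gamma_{w,c}$ inside the removed part.
As in \cite{l_imm}, the end of the process is a problem on a graph of bounded degree.
Several ideas are borrowed.
Labeled hyperedges that remember hidden minors appear in \cite{l_def}.
Our treatment of long thin parts of a graph follows the use of linked path-decompositions by Dvo\v{r}\'ak and Norin \cite{dn}.
Homogeneous flat walls are due to Robertson and Seymour \cite{rs13}, and one counting step is the protrusion argument of \cite{kim}.

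Section \ref{sec:not} collects notation and known results.
Section \ref{sec:red} defines demands and reductions, and shows how reductions produce a coloring.
Section \ref{sec:conf} describes three reducible configurations.
In Section \ref{sec:proof} we show that one of them is always present and deduce the results above.
Section \ref{sec:rem} has some final remarks.

\section{Notations} \label{sec:not}

Let $G$ be a graph.
For $X\subseteq V(G)$, let $N(X)$ be the set of vertices outside $X$ with a neighbor in $X$.
We call $X$ {\it connected} if $G[X]$ is nonempty and connected, and we identify components with their vertex sets.
Two disjoint sets are {\it adjacent} if some edge joins them.
A {\it model} of a graph $H$ in $G$ is a family of disjoint connected {\it branch sets}, one for each vertex of $H$, in which adjacent vertices have adjacent branch sets.
The graph $G^\rho$ has vertex set $V(G)$, and joins the pairs at distance at most $\rho$ in $G$.

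The following is a consequence of the theorem of Bonamy et al.\ \cite{asdim} that $K_h$-minor free graphs have asymptotic dimension at most $2$.
The case $\rho=1$ is the theorem of \cite{lo}, which is derived from the torso reduction in \cite{l_imm}.

\begin{theorem}[\cite{asdim}] \label{power}
For all $h,\Delta,\rho$ there exists $m$ such that $F^\rho$ has a $3$-coloring with clustering $m$ whenever $F$ is $K_h$-minor free and has maximum degree at most $\Delta$.
\end{theorem}

The next facts are standard.

\begin{lemma} \label{sparse}
For every $h$ there exists $\gamma$, and for all $h$ and $\epsilon>0$ there exists $s$, such that the following hold for every $K_h$-minor free graph $G$.
\begin{enumerate}
\item Let $X\subseteq V(G)$, and let $\mathcal B$ be a family of disjoint connected subsets of $V(G)-X$. Then at most $\gamma\lvert X\rvert$ members of $\mathcal B$ have $h$ or more neighbors in $X$, and the sets $N(B)\cap X$ with $B\in\mathcal B$ take at most $\gamma(\lvert X\rvert+1)$ values.
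\item Deleting some set of at most $\epsilon\lvert V(G)\rvert$ vertices leaves only components with at most $s$ vertices.
\end{enumerate}
\end{lemma}

\begin{pf}
Statement 2 follows from the separator theorem of \cite{ast} by the recursion in \cite{lt}.
For Statement 1, recall that $K_h$-minor free graphs are $d$-degenerate for some $d=d(h)$ \cite{mader}.
Start with the edgeless graph on $X$ and go through $\mathcal B$.
If a member has two neighbors in $X$ that are not yet joined, join one such pair.
The result is a minor of $G$, so it has at most $d\lvert X\rvert$ edges and at most $2^d\lvert X\rvert+1$ cliques.
If $B$ added no edge, then $N(B)\cap X$ is one of these cliques and has fewer than $h$ vertices.
So we can take $\gamma=d+2^d$.
\end{pf}

We use walls as in \cite{ktw}.
An {\it $r$-wall} is a subdivided hexagonal grid with $r$ horizontal and $r$ vertical paths.
It is $2$-connected, has maximum degree at most $3$, and has an outer cycle with four corners.
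A {\it subwall} is a wall formed by consecutive horizontal and consecutive vertical paths.
For a subwall $\sigma$ of $W$, let $\sigma^+$ be the subwall that has ten more paths on each of the four sides, and let $\sigma^{+i}$ be the result of enlarging $i$ times.
We call $\sigma$ {\it deep} if $\sigma^+$ exists and avoids the outer cycle of $W$.

A {\it flat triple} $(A,K,W)$ in $G$ consists of a wall $W$ in $G$ and sets $A\subseteq V(G)$ and $V(W)\subseteq K\subseteq V(G)-A$ such that
\begin{itemize}
\item every vertex of $K$ with a neighbor outside $K\cup A$ is on the outer cycle of $W$, and
\item $G[K]$ does not have two disjoint paths joining the two pairs of opposite corners.
\end{itemize}
The grid theorem \cite{rs5} and the flat wall theorem \cite{rs13,ktw} give the following.

\begin{theorem} \label{flat}
For every $h$ there exists $a$, and for all $h,r$ there exists $\tau$, such that if $G$ is $K_h$-minor free and $J$ is a subgraph of $G$ of tree-width greater than $\tau$, then $G$ has a flat triple $(A,K,W)$ in which $\lvert A\rvert\leq a$ and $W$ is an $r$-wall contained in $J$.
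\end{theorem}

Given a flat triple and a deep subwall $\sigma$, let $\cl\sigma$ be the union of $V(\sigma)$ and the components of $G-(A\cup V(W))$ adjacent to $V(\sigma)$.
This is a connected subset of $K$, and it has the usual locality property of flat walls:
\begin{equation} \label{local}
N(\cl\sigma)\subseteq A\cup(V(\sigma^+)-V(\sigma)).
\end{equation}
Indeed, otherwise some path $Q$ in $G[K]$ with no internal vertex in $W$ joins a vertex $x$ of $\sigma$ to a vertex $y$ of $W$ outside $\sigma^+$.
Since ten layers of $W$ surround $x$ and avoid $y$, there are three disjoint paths in $W$, one joining two opposite corners and the others joining $x$ and $y$ to the remaining corners.
With $Q$ they contradict flatness.

We also need Thomassen's form of the two paths theorem.
The set $X$ below is the vertex set of the planar part (the rib) of a web that contains $J$ as a spanning subgraph.

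\begin{theorem}[\cite{thomassen}] \label{web}
Let $x_1,x_2,x_3,x_4$ be distinct vertices of a graph $J$ that does not have two disjoint paths joining $x_1$ to $x_3$ and $x_2$ to $x_4$.
Then there is a set $X\subseteq V(J)$ containing these four vertices such that $J[X]$ has no $K_4$ subgraph and each component of $J-X$ has at most three neighbors.
\end{theorem}

\section{From reductions to the whole graph} \label{sec:red}

In Sections \ref{sec:red}--\ref{sec:proof} we fix $k\geq1$ and $c\geq2$, and all constants may depend on them.
We write $\Gamma_w$ for $\Gamma_{w,c}$, and call a model of it a {\it $w$-model}.
Let $h$ be the largest number of vertices of a graph $\Gamma_w$ with $\lvert w\rvert=k+1$.

Here is a sketch of the proof.
We delete sets of bounded size until nothing is left, and then color them in reverse order.
When a set $D$ is deleted, we ask that certain sets of its neighbors receive few colors, so that there is room to color $D$ later.
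We ask to save $j$ colors on a set $Y$ only if $D$ hides many $w$-models complete to $Y$ for a word $w$ of weight $j$.
The excluded minors then ensure that we never ask for too much.

Usually we can color $D$ so that no monochromatic edge leaves it.
The exception occurs inside a flat wall.
There monochromatic edges may leave $D$, but they form a graph of bounded degree, and their ends in $D$ have two colors to spare.
Theorem \ref{power} tells us which two colors each of these vertices should avoid.

A {\it demand} on a graph $G$ is a pair $(e,w)$, where $e\subseteq V(G)$ and $w$ is a nonempty word.
An {\it instance} $(G,\D)$ is a graph with a finite set of demands.
A coloring $\varphi:V(G)\to[k]$ is {\it valid} if
\[
\lvert\varphi(e)\rvert\leq k-\lvert w\rvert\qquad\text{for every }(e,w)\in\D.
\]
Let $G^+$ be obtained from $G$ by making each set $e$ a clique.
Let $G^*$ be the infinite graph obtained from $G^+$ by adding, for each $(e,w)\in\D$, infinitely many disjoint copies of $\Gamma_w$ complete to $e$.
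These copies are the {\it gadgets} of the demand.
{\bf Unless we say otherwise, adjacency, connectivity and $N(\cdot)$ refer to $G^+$, and models are taken in $G^*$.}

The instance is {\it admissible} if there is no $w$-model with $\lvert w\rvert=k+1$.
Lowering the last letter of a word by one, and deleting it if it becomes $0$, gives a subgraph.
So an admissible instance has no $w$-model with $\lvert w\rvert>k$.
Hence its demands satisfy $\lvert w\rvert\leq k$, and $\lvert w\rvert\leq k-1$ if $e\neq\emptyset$.
Also, $G^+$ is $K_h$-minor free.

A model is {\it attached to} a set $Y$ if it avoids $Y$ and each branch set is adjacent to each vertex of $Y$.
It is {\it supported by} a set $D\subseteq V(G)$ if it uses only vertices of $D$ and of gadgets of demands $(e,w)$ with $e\cap D\neq\emptyset$.
A finite set $\D'$ of demands on $G-D$ is {\it backed by $D$} if, for each $(Y,w)\in\D'$, we can choose $h+\lvert Y\rvert$ $w$-models attached to $Y$ and supported by $D$, with all the chosen models disjoint.
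The {\it reduced instance} then consists of $G-D$, the demands in $\D$ that do not meet $D$, and the demands in $\D'$.

\begin{lemma} \label{back}
If $(G,\D)$ is admissible and $\D'$ is backed by $D$, then the reduced instance is admissible.
\end{lemma}

\begin{pf}
Suppose that the reduced instance has a $u$-model with $\lvert u\rvert=k+1$.
The neighborhood of a gadget is a clique.
So if a gadget contains no entire branch set, we still have a $u$-model after deleting it.
We may therefore assume that at most $h$ gadgets of each new demand are used.

For each $(Y,w)\in\D'$, these gadgets are obtained by contracting $h$ of the chosen models.
Contracting the other $\lvert Y\rvert$ models into distinct vertices of $Y$ makes $Y$ a clique.
Hence $\Gamma_u$ is a minor of $G^*$, a contradiction.
\end{pf}

Most of our models come from the next lemma.
A {\it track} is a sequence of disjoint connected subsets of $V(G)$ in which consecutive sets are adjacent.

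\begin{lemma} \label{tracks}
Let $j\geq0$ and $n=c(c+1)^j$.
In an instance $(G,\D)$, let $Y\subseteq V(G)$, and let $(B_{i,t}:t\in[n])$ for $i\in[j]$ be tracks disjoint from each other and from $Y$.
In Statements 1 and 2, suppose that for each $t\in[n]$ there is a demand $(e_t,w)$ such that $e_t$ contains $Y$ and meets each of $B_{1,t},\dots,B_{j,t}$.
\begin{enumerate}
\item If there are distinct vertices $x_t\in e_t$ outside $Y$ and the tracks, then there is a $1^{j+1}w$-model attached to $Y$.
\item If $j\geq1$ and $e_t$ also meets $B_{1,t+1}$ for all $t<n$, then there is a $1^{j-1}2w$-model attached to $Y$.
\item If $j\geq1$ and each $B_{1,t}$ is adjacent to every vertex of $Y$ and to $B_{2,t},\dots,B_{j,t}$, then there is a $1^{j-1}2$-model attached to $Y$.
\end{enumerate}
The model is supported by the union of the tracks and, in Statement 1, the vertices $x_t$.
\end{lemma}

\begin{pf}
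We first prove the following by induction on $j$.
\begin{itemize}
\item[($*$)] Let $u$ be a nonempty word. Suppose we have $j$ disjoint tracks of length at least $(c+1)^j$, and for each $t$ a $u$-model attached to $Y$ whose branch sets are all adjacent to the $t$-th set of every track. If the models, the tracks and $Y$ are disjoint, then the models and tracks contain a $1^ju$-model attached to $Y$.
\end{itemize}
This is trivial for $j=0$.
For $j\geq1$, contract the first track to a vertex $v$ and split the indices into $c+1$ runs of length at least $(c+1)^{j-1}$.
By induction each run gives a $1^{j-1}u$-model attached to $Y\cup\{v\}$.
Merge one of these models into $v$, which makes $v$ adjacent to every vertex of $Y$.
Together with the other $c$ models this proves ($*$).

For Statement 1, apply ($*$) to the $1w$-models formed by $x_t$ and $c$ gadgets of $(e_t,w)$.
For Statements 2 and 3, split $[n]$ into runs of length $c$, and within each run merge the sets of each track other than the first.
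The sets $B_{1,t}$ of one run form a $2$-model.
In Statement 2, the gadgets of the demands $(e_t,w)$ extend it to a $2w$-model, and the required adjacencies hold because each $e_t$ is a clique.
Apply ($*$) to these models and the $j-1$ merged tracks.
\end{pf}

A {\it $\Delta$-reduction} of an instance $(G,\D)$ consists of a nonempty set $D$ of at most $\Delta$ vertices, a set $S\subseteq D$ of {\it flexible} vertices, and a set $\D'$ of demands backed by $D$, with the following property.
Whenever each $v\in S$ is given a set $\Phi(v)$ of at most two colors, every valid coloring of the reduced instance extends to a valid coloring $\varphi$ of $(G,\D)$ such that
\begin{itemize}
\item[(R1)] $\varphi(v)\notin\Phi(v)$ for every $v\in S$, and
\item[(R2)] every monochromatic edge of $G$ between $D$ and $V(G)-D$ has an end in $S$, and both of its ends have degree at most $\Delta$ in $G$.
\end{itemize}

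We choose the sets $\Phi(v)$ by a trick of Kolmogorov and Ostrand from dimension theory; see \cite{bdlm}.

\begin{lemma} \label{cover}
For all $\ell,\Delta,\rho$ there exists $m$ such that every $K_h$-minor free graph $F$ of maximum degree at most $\Delta$ has vertex sets $U_1,\dots,U_\ell$ for which every vertex lies in at least $\ell-2$ of the sets, and each component of each $F^\rho[U_i]$ has at most $m$ vertices.
\end{lemma}

\begin{pf}
The case $\ell\leq2$ is trivial, and $\ell=3$ is Theorem \ref{power}.
Let $\ell\geq3$, and take sets $U_1,\dots,U_\ell$ for the parameter $3\rho$.
Let $U_i'$ be the set of vertices within distance $\rho$ of $U_i$.
Each component of $F^\rho[U_i']$ lies within distance $\rho$ of one component of $F^{3\rho}[U_i]$, so it has bounded size.

Let $U'_{\ell+1}$ consist of the vertices that lie in exactly $\ell-2$ of $U_1',\dots,U_\ell'$.
Now every vertex lies in at least $\ell-1$ of the new sets.
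A vertex of $U'_{\ell+1}$ lies in $U_i$ if and only if it lies in $U_i'$, and it lies in some $U_i$.
So if two vertices of $U'_{\ell+1}$ are within distance $\rho$ and one is in $U_i$, then so is the other.
Hence each component of $F^\rho[U'_{\ell+1}]$ is contained in a component of some $F^{3\rho}[U_i]$.
\end{pf}

\begin{lemma} \label{whole}
Suppose that every admissible instance with at least one vertex has a $\Delta$-reduction.
Then there exists $\eta$ such that $G$ has a $k$-coloring with clustering $\eta$ whenever $(G,\emptyset)$ is admissible.
\end{lemma}

\begin{pf}
In this proof adjacency refers to $G$.
By Lemma \ref{back}, we can apply reductions until no vertex remains.
Let $D_1,D_2,\dots$ be the deleted sets, let $S_i\subseteq D_i$ be the flexible vertices, and let $G_i=G[D_i\cup D_{i+1}\cup\cdots]$.
Call an edge {\it loose at step $i$} if it joins $S_i$ to a later set and both ends have degree at most $\Delta$ in $G_i$.

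Let $F$ be the spanning subgraph of $G$ formed by the loose edges and the edges inside the sets $D_i$.
If $i$ is the first step at which a vertex is on a loose edge, then that vertex has degree at most $\Delta$ in $G_i$, and all its loose edges belong to $G_i$.
So $F$ has maximum degree at most $2\Delta$.
Take $U_1,\dots,U_k$ and $m$ from Lemma \ref{cover} for $F$ and $\rho=\Delta+1$, and put $\Phi(v)=\{i:v\notin U_i\}$.

The empty coloring is valid for the last instance.
Extend it through the reductions in reverse order, and let $M$ be a monochromatic component of $G$ with color $i$.
By (R2), $M$ is a subgraph of $F$.
Every connected subgraph of $M$ with $\Delta+1$ vertices has a loose edge, and so has a flexible vertex.
By (R1), the flexible vertices of $M$ are in $U_i$, and thus they lie in one component of $F^{\Delta+1}[U_i]$.
If $M$ has more than $\Delta$ vertices, then each of them is within distance $\Delta$ in $F$ of one of these at most $m$ vertices.
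So we can take $\eta=m(2\Delta+1)^\Delta$.
\end{pf}

\section{Three reducible configurations} \label{sec:conf}

Throughout this section $(G,\D)$ is an admissible instance.
A number is {\it bounded} if it is at most a function of $k$, $c$ and the parameter $b$ or $a$ of the lemma at hand.
In particular, it does not depend on $f$.

\begin{lemma} \label{sunflower}
For every $b$ there exists $n_1$ such that the following holds for all $f$.
If $\lvert Y\rvert\leq b$, and $G^+-Y$ has $n_1$ components with neighborhood $Y$ and at most $f$ vertices each, then $(G,\D)$ has an $n_1f$-reduction.
\end{lemma}

\begin{pf}
The {\it profile} of such a component $I$ is the set of pairs $(e\cap Y,w)$ over the demands $(e,w)$ meeting $I$.
The number of profiles is bounded, so we can let $D$ be the union of as many components with a common profile as we need.
Let $S=\emptyset$.
Let $\D'$ consist of $(Y,1)$ and of $(Y',1w)$ for each $(Y',w)$ in the profile.
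Each component $I$ is a $1$-model attached to $Y$, and a vertex of $e\cap I$ with $c$ gadgets of $(e,w)$ is a $1w$-model attached to $e\cap Y$.
So $\D'$ is backed by $D$.

A valid coloring of the reduced instance misses a color on $Y$, and we give this color to all of $D$.
A demand $(e,w)$ meeting $D$ has $e\subseteq D\cup Y$, so it receives at most $(k-\lvert w\rvert-1)+1$ colors.
\end{pf}

The other two lemmas use the following way to pass to a {\it homogeneous} object.
Suppose that each interval is assigned a set of {\it features} from a list of $q$ possibilities, and that every feature of a subinterval is a feature of the interval.
Start with an interval of length $\ell^{q+1}m$.
As long as some subinterval that is $\ell$ times shorter has fewer features, pass to it.
After at most $q$ steps we reach an interval of length at least $\ell m$ that has the same features as all its subintervals that are $\ell$ times shorter.
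The same argument applies to subwalls.

A {\it strip} of length $n$ consists of disjoint sets $Y,Z_0,C_1,Z_1,\dots,C_n,Z_n$ of vertices, with all $Z_t$ of the same size $p\geq1$, such that the following hold for the sets $Q_t=Z_{t-1}\cup C_t\cup Z_t$.
\begin{itemize}
\item[(S1)] Every edge with an end in $C_1\cup Z_1\cup\dots\cup Z_{n-1}\cup C_n$ has an end in $Y$ or has both ends in some $Q_t$.
\item[(S2)] There are $p$ disjoint paths, the {\it rails}, each of which runs from $Z_0$ to $Z_n$, meets every $Z_t$ once, and goes from $Z_{t-1}$ to $Z_t$ within $Q_t$.
\end{itemize}
Its {\it width} is $\lvert Y\rvert+p$, and its {\it size} is $\lvert Q_1\cup\dots\cup Q_n\rvert$.

\begin{lemma} \label{strip}
For every $b$ there exists $n_2$ such that the following holds for all $f$.
If there is a strip of length $n_2$, width at most $b$ and size at most $f$, then $(G,\D)$ has an $f$-reduction.
\end{lemma}

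\begin{pf}
Let $z_{t,i}$ be the vertex of the $i$-th rail in $Z_t$.
For $0\leq t<n_2$, let $L_t$ be the union of $Z_{t+1}$ and the components of $G^+[C_{t+1}]$ adjacent to $Z_{t+1}$.
Every component of $G^+[L_t]$ meets $Z_{t+1}$.
So we can partition $L_t$ into connected sets $P_{t,1},\dots,P_{t,p}$, where $P_{t,i}$ contains the part of the $i$-th rail in $C_{t+1}\cup Z_{t+1}$.

A demand $(e,w)$ {\it starts at $t$} if $e-Y$ is contained in $Q_{t+1}$ but not in $Z_t$.
For such a demand define
\begin{itemize}
\item $I_t(e)=\{i:z_{t,i}\in e\}$ and $I_t'(e)=\{i:e\cap P_{t,i}\neq\emptyset\}$;
\item $j_t(e)=\lvert I_t(e)\cup I_t'(e)\rvert$ if $I_t'(e)$ is nonempty and disjoint from $I_t(e)$, and $j_t(e)=\lvert I_t(e)\cup I_t'(e)\rvert+1$ otherwise.
\end{itemize}
In both cases $j_t(e)\geq\lvert I_t(e)\rvert+1$.

The {\it forward profile} at $t$ records which sets $P_{t,i}$ are adjacent to which vertices of $Y$ and to which vertices $z_{t,i'}$.
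It also records the set of quadruples $(e\cap Y,w,I_t(e),I_t'(e))$ over the demands starting at $t$.
{\it Backward profiles} are defined in the same way in the reversed strip.
The features of an interval $[t,t']$ are
\begin{itemize}
\item the forward profiles at $t,\dots,t'-1$ and the backward profiles at $t+1,\dots,t'$, and
\item the sets $Y'\subseteq Y$ such that some connected subset of $Q_{t+1}\cup\dots\cup Q_{t'}$ is adjacent to every vertex of $Y'$.
\end{itemize}
The number of possible features is bounded.
Let $\ell$ be a large bounded number, specified below.
If $n_2$ is large enough, then some interval $[t_0,t_1]$ splits into $\ell$ consecutive subintervals, called {\it windows}, each of which has all the features of $[t_0,t_1]$.

Let the {\it core} be $C_{t_0+2}\cup Z_{t_0+2}\cup\dots\cup Z_{t_1-2}\cup C_{t_1-1}$.
Let $D$ be the union of the core, the set $L_{t_0}$, and the corresponding set at $t_1$ in the reversed strip.
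Then $N(D)\subseteq Y\cup Z_{t_0}\cup Z_{t_1}$.
Let $S=\emptyset$.

Call a pair $(Y',u)$ {\it available} if, for some bounded $m$, the union of the sets $Q_t$ in any $m$ consecutive windows supports a $u$-model attached to $Y'$, and this model uses only gadgets of demands $(e,w)$ with $e-Y$ in that union.
If $Y'\subseteq Y$ is a feature of $[t_0,t_1]$, then $(Y',1)$ is available.

\medskip
\noindent{\bf Claim 1:} If $(e,w)$ starts at $t$, where $t_0\leq t<t_1$, then $(e\cap Y,u)$ is available for some word $u$ of weight $\lvert w\rvert+j_t(e)$.

\medskip
\noindent{\bf Proof of Claim 1:}
Write $I=I_t(e)$ and $I'=I_t'(e)$.
In every second window choose an index $t'$ with the same forward profile as $t$, and a demand $(e',w)$ that starts at $t'$ and has the same quadruple as $(e,w)$.
Enlarge the $i$-th rail by the sets $P_{t',i}$, and cut it just after each of these sets to obtain a track.

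If $I'=\emptyset$, then each $e'$ has a vertex in $C_{t'+1}-L_{t'}$, which is on no track.
Apply Lemma \ref{tracks}(1) to the tracks indexed by $I$.
If $I'$ is nonempty and disjoint from $I$, then fix $i\in I'$.
Apply Lemma \ref{tracks}(1) to the tracks indexed by $(I\cup I')-\{i\}$, with the extra vertices taken from the sets $e'\cap P_{t',i}$.
Finally, if some $i$ is in $I\cap I'$, then cut the $i$-th enlarged rail between $z_{t',i}$ and $P_{t',i}$ instead.
Apply Lemma \ref{tracks}(2) to the tracks indexed by $I\cup I'$, with this track first.
$\Box$

\medskip
Define the {\it swap graph} on $[p]$ by joining distinct $i$ and $i'$ if $P_{t_0,i}$ is adjacent to $z_{t_0,i'}$ and $P_{t_0,i'}$ is adjacent to $z_{t_0,i}$.
For a component $\Omega$ of the swap graph, let
\[
P_\Omega=\bigcup_{i\in\Omega}P_{t_0,i},\qquad Y_\Omega=N(P_\Omega)\cap Y,\qquad J_\Omega=\{i:z_{t_0,i}\in N(P_\Omega)\}.
\]
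Note that $\Omega\subseteq J_\Omega$.

\medskip
\noindent{\bf Claim 2:} $(Y_\Omega,1^{\lvert J_\Omega\rvert-1}2)$ is available.

\medskip
\noindent{\bf Proof of Claim 2:}
In every second window choose an index $t$ with the same forward profile as $t_0$.
Move one token along each rail indexed by $J_\Omega$, and let each token collect the vertices it visits.
At a chosen index $t$, the token at $z_{t,i}$ normally collects $P_{t,i}$ and leaves from $z_{t+1,i}$.
If $ii'$ is an edge of the swap graph in $\Omega$, we may instead send the token at $z_{t,i}$ through $P_{t,i'}$ and the token at $z_{t,i'}$ through $P_{t,i}$.
Different tokens collect disjoint connected sets.
Since $\Omega$ is connected, a bounded number of swaps produces any permutation of the tokens in $\Omega$.

Designate one token in $\Omega$ as the first.
In one {\it phase}, do the following.
\begin{itemize}
\item For each $i\in\Omega$, bring the first token to rail $i$ and pass a chosen index without a swap.
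\item For each other token in $\Omega$, bring it and the first token to the two ends of an edge of the swap graph, and pass a chosen index without a swap.
\end{itemize}
The set collected by the first token in a phase is adjacent to every vertex of $Y_\Omega$, and to the set collected in that phase by each other token.
A phase takes a bounded number of windows, and successive phases give tracks.
The claim follows from Lemma \ref{tracks}(3).
$\Box$

\medskip
Both claims also hold in the reversed strip.
Let $\D'$ consist of the pairs they provide in both directions, and of the pairs $(Y',1)$ for features $Y'\subseteq Y$.
The number of these pairs and the numbers $m$ in their availability have bounds independent of $\ell$.
So if $\ell$ is large enough, we can give each required model its own run of windows, with the runs disjoint and inside the core.
Hence $\D'$ is backed by $D$.

Let $\varphi$ be a valid coloring of the reduced instance.
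By Claim 2, at most $k-\lvert J_\Omega\rvert-1$ colors appear on $Y_\Omega$.
So at most $k-1$ colors appear on the neighbors of $P_\Omega$ outside $D$, and we give all of $P_\Omega$ a color missing there.
Do the same at the other end of $D$.
Give each component of the core one color that is missing on its neighbors in $Y$, which is possible because of the demands $(Y',1)$.
No monochromatic edge leaves $D$.

Let $(e,w)\in\D$ meet $D$.
By Claim 1 and symmetry, it suffices to find $t$ with $t_0\leq t<t_1$ such that the demand starts at $t$ and $\lvert\varphi(e-Y)\rvert\leq j_t(e)$.

Suppose that $e$ meets the core.
It cannot meet both $Z_{t_0+1}$ and $Z_{t_1-1}$, so we may assume that it misses the latter.
Its vertices in the core have one color.
If it meets $Z_{t_0+1}$, then it starts at $t=t_0+1$, and $e-Y$ has at most $\lvert I_t(e)\rvert+1\leq j_t(e)$ colors.
Otherwise $e-Y$ is monochromatic, and any $t$ at which the demand starts will do.

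Now suppose that $e$ misses the core.
We may assume that $e$ meets $L_{t_0}$, so $e\subseteq Y\cup Z_{t_0}\cup L_{t_0}$.
Write $I=I_{t_0}(e)$ and $I'=I'_{t_0}(e)$.
Since $e$ is a clique, $I\cap I'$ is a clique of the swap graph, so the sets $P_{t_0,i}$ with $i\in I\cap I'$ share a color.
Thus $e-Y$ has at most $\lvert I\rvert+\lvert I'-I\rvert$ colors if $I\cap I'=\emptyset$, and at most one more otherwise.
This number is $j_{t_0}(e)$, and the lemma is proved.
\end{pf}

\begin{lemma} \label{wall}
For every $a$ there exists $r_1$ such that the following holds for all $f$.
Let $(A,K,W)$ be a flat triple in $G^+$ with $\lvert A\rvert\leq a$.
If some deep $r_1$-subwall $\sigma_0$ satisfies $\lvert\cl{\sigma_0}\cup N(\cl{\sigma_0})\rvert\leq f$, then $(G,\D)$ has an $f$-reduction.
\end{lemma}

\begin{pf}
Let $B$ be the vertex set of the block of $G^+[K]$ that contains $W$.
Apply Theorem \ref{web} to $G^+[B]$ and the corners of $W$, obtaining $X\subseteq B$.
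Call the components of $G^+[K]-X$ {\it cells}.
No path in $G^+[K]$ leaves $B$ and returns to it.
So a cell either avoids $B$ and has at most one neighbor in $K$, or has the same neighbors in $K$ as some component of $G^+[B]-X$.
Thus every cell has at most three neighbors in $K$.

For a demand $(e,w)$ with $e\not\subseteq A$, let $j(e)=3$ if $\lvert e-A\rvert\geq3$ and $\lvert e\cap B\rvert\geq2$, and let $j(e)=\min\{\lvert e-A\rvert,2\}$ otherwise.
The features of a subwall $\sigma$ of $\sigma_0$ are the vertices of $A$ adjacent to $\cl\sigma$, and the triples $(e\cap A,w,j(e))$ for the demands meeting $\cl\sigma$.
The number of possible features is bounded.
Let $\ell$ be a large bounded number.
If $r_1$ is large enough, then for some $m\geq100$ there is an $\ell m$-subwall $W_1$ of $\sigma_0$ that has the same features as each of its $m$-subwalls.

Let $W_2$ be the subwall with $W_2^{+4}=W_1$.
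Let $D$ be the union of $\cl{W_2}$ and all cells with a neighbor in $X\cap\cl{W_2}$.
Let $S=X\cap D=X\cap\cl{W_2}$.

\medskip
\noindent{\bf Claim 1:} $D-S$ is a union of cells, each with a neighbor in $S$, and $D\cup N(D)\subseteq\cl{W_1}\cup A$.

\medskip
\noindent{\bf Proof of Claim 1:}
For $0\leq i\leq3$, let $R_i=V(W_2^{+(i+1)})-V(W_2^{+i})$.
These four sets are disjoint and connected.
Each of them, and also $V(W_2)$, is joined to the corners of $W$ by four disjoint paths.
The corners are in $X$, so none of these five sets is contained in a cell.
Since $\cl{W_2}$ is connected, every cell that meets it has a neighbor in $X\cap\cl{W_2}$.
This proves the first assertion.

Let $I$ be a cell in $D$.
Some $R_i$ avoids its at most three neighbors in $K$, and therefore avoids $I$ as well.
By (\ref{local}), $I\subseteq\cl{W_2^{+i}}$.
So $D\subseteq\cl{W_2^{+3}}$, and the second assertion follows from (\ref{local}).
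$\Box$

\medskip
Let $A_1=A\cap N(\cl{W_1})$.
Let $\D'$ consist of $(A_1,12)$ and of $(e\cap A,1^{j(e)}w)$ for each demand $(e,w)$ meeting $\cl{W_1}$.

\medskip
\noindent{\bf Claim 2:} $\D'$ is backed by $D$.

\medskip
\noindent{\bf Proof of Claim 2:}
As $\ell$ is large, we can choose a long horizontal row of $m$-subwalls $\sigma_1,\sigma_2,\dots$ such that the subwalls $\sigma_t^{+2}$ are disjoint and lie in $W_2$.
By (\ref{local}), the sets $\cl{\sigma_t^+}$ are disjoint.
Take a horizontal path of $W_2$ above all the $\sigma_t^+$ and another below them.
Join $\sigma_t^+$ to these two paths by disjoint vertical subpaths of $W_2$, which meet $\sigma_t^+$ only in vertices $p_t$ and $q_t$, respectively.
The upper horizontal path and the vertical subpaths meeting it form a track whose $t$-th set contains $p_t$.
Similarly there is a lower track whose $t$-th set contains $q_t$.
We need only a bounded number of models, and we build them on disjoint runs of indices $t$.

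For $(A_1,12)$, remove the vertices $p_t$ from the upper track and add $\cl{\sigma_t^+}$ to the $t$-th set of the lower track.
That set is now adjacent to every vertex of $A_1$ and to the $t$-th set of the upper track.
Apply Lemma \ref{tracks}(3).

Now consider a feature $(A',w,j)$.
For each $t$, choose a demand $(e_t,w)$ with this triple that meets $\cl{\sigma_t}$.
By (\ref{local}), $e_t-A\subseteq\cl{\sigma_t}\cup V(\sigma_t^+)$.
We claim that $\cl{\sigma_t^+}$ contains $j-1$ disjoint paths from $e_t-A$ to $\{p_t,q_t\}$, and that the path can be chosen to end at $p_t$ if $j=2$.
For $j\leq2$ this holds because $\cl{\sigma_t^+}$ is connected.

If $j=3$, then $e_t$ has two vertices in $B$.
So there are two disjoint paths in $G^+[B]$ from $e_t$ to $W$, each meeting $W$ only in its last vertex.
By (\ref{local}), they lie in $\cl{\sigma_t^+}$ and end in $\sigma_t^+$.
As $\sigma_t^+$ is $2$-connected, no single vertex separates $e_t-A$ from $\{p_t,q_t\}$ in $\cl{\sigma_t^+}$.
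Menger's theorem gives the required paths.

We may assume that each path has exactly one vertex in $e_t$.
Since $\lvert e_t-A\rvert\geq j$, some vertex $x_t\in e_t-A$ is on none of them.
Add the paths to the tracks at which they end, and apply Lemma \ref{tracks}(1) to these $j-1$ tracks.
We obtain a $1^jw$-model attached to $A'$.
All our models are supported by $\cl{W_2}\subseteq D$.
$\Box$

\medskip
Let $\varphi$ be a valid coloring of the reduced instance, so $\lvert\varphi(A_1)\rvert\leq k-3$.
Give each $v\in S$ a color outside $\varphi(A_1)\cup\Phi(v)$.
Then color each cell $I\subseteq D$ with a single color as follows.
\begin{itemize}
\item If its neighbors in $K$ have at most two colors, use a color that appears neither on them nor on $A_1$.
\item If they have three colors, use the color of a neighbor in $S$.
\end{itemize}
In either case, $I$ and its neighbors in $K$ have at most three colors in total, and no monochromatic edge joins $I$ to a vertex outside $D$.
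No monochromatic edge joins $D$ to $A$ either.
So, by Claim 1, a monochromatic edge leaving $D$ has an end in $S$ and has both ends in $\cl{W_1}\subseteq\cl{\sigma_0}$.
Vertices of $\cl{\sigma_0}$ have degree at most $f$, and $\lvert D\rvert\leq f$.
Hence (R1) and (R2) hold.

Let $(e,w)\in\D$ meet $D$.
The clique $e-A$ either consists of at most three vertices of $X$, or lies in the union of a cell in $D$ and its neighbors in $K$.
So it has at most three colors.
If it has three, then at least two of its vertices are in $X\subseteq B$, and $j(e)=3$.
Thus $\lvert\varphi(e-A)\rvert\leq j(e)$ in all cases.
Since $\lvert\varphi(e\cap A)\rvert\leq k-\lvert w\rvert-j(e)$, the coloring is valid.
\end{pf}

\section{Proof of Theorem \ref{main}} \label{sec:proof}

\begin{lemma} \label{exists}
There exists $\Delta$ such that every admissible instance with at least one vertex has a $\Delta$-reduction.
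\end{lemma}

\begin{pf}
We choose constants in the following order.
\begin{itemize}
\item Take $\gamma$ from Lemma \ref{sparse}, $a$ from Theorem \ref{flat}, and $r_1$ from Lemma \ref{wall}.
\item Choose $r$ so that every $r$-wall has $3a+2$ deep $r_1$-subwalls $\sigma$ whose enlargements $\sigma^+$ are disjoint. Take $\tau$ from Theorem \ref{flat} for this $r$.
\item Let $b=h+3\tau+2$, and take $n_1$ and $n_2$ from Lemmas \ref{sunflower} and \ref{strip}.
\item Let $m_0=2$. For $\beta\in[b]$, use the sunflower lemma to choose $m_\beta$ so that any $m_\beta$ distinct sets of size at most $\beta$ include a sunflower with $(n_2+1)m_{\beta-1}$ members of equal size.
\item Let $d=2^{b+1}n_1$, $f=d^{m_b}$ and $C=(1+\gamma n_1f)(1+2\gamma(\tau+1))$.
\item Take $s$ from Lemma \ref{sparse} for $\epsilon=1/(3C)$.
\item Let $\Delta=df+b+1+(3C+1)(s+a+1)$.
\end{itemize}
Suppose that $(G,\D)$ is admissible, has at least one vertex, and has no $\Delta$-reduction.

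\medskip
\noindent{\bf Claim 1:} If $I$ is connected, $\lvert N(I)\rvert\leq b-\tau$ and $G^+[I]$ has tree-width at most $\tau$, then $\lvert I\rvert\leq f$.

\medskip
\noindent{\bf Proof of Claim 1:}
Take a rooted tree-decomposition of $G^+[I]$ of width at most $\tau$, and order $I$ by the depth of the highest bag containing each vertex.
For $v\in I$, let $J_v$ be the component containing $v$ in the subgraph induced by $v$ and the later vertices.
The neighbors of $J_v$ in $I$ lie in the highest bag containing $v$, so $\lvert N(J_v)\rvert\leq b$.
The sets $J_v$ form a rooted tree, in which the children of $J_v$ are the components of $J_v-\{v\}$.

Suppose that $\lvert I\rvert>f$, and let $J$ be a minimal set in this tree with more than $f$ vertices.
If $J$ or one of its descendants has $d$ children, then $n_1$ of them have the same neighborhood, and Lemma \ref{sunflower} gives a reduction.
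So $\lvert J\rvert\leq df+1$.
Also, the subtree rooted at $J$ has $\lvert J\rvert>d^{m_b}$ nodes, so it has a downward path with $m_b$ nodes.

Let $\beta\leq b$ be least such that $J$ contains a strictly decreasing chain of $m_\beta$ connected sets, each with at most $\beta$ neighbors.
If one connected set is properly contained in another, then the smaller has a neighbor in the larger.
So $\beta\geq1$, and the sets in the chain have distinct neighborhoods.
Pass to a subchain of length $(n_2+1)m_{\beta-1}$ whose neighborhoods form a sunflower with kernel $Y$ and petals of size $p\geq1$.
Split it into $m_{\beta-1}$ runs of length $n_2+1$.

Consider a run $J_0\supset\dots\supset J_n$, where $n=n_2$, and write $Z_t=N(J_t)-Y$.
The sets $Z_t$ are disjoint, so $Z_t\subseteq J_{t-1}$ for $t\geq1$.
With $C_t=J_{t-1}-(J_t\cup Z_t)$, condition (S1) holds.
Let $Q$ be the subgraph of $G^+$ induced by $Z_0\cup(J_0-J_n)$.
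Each $Z_t$ separates $Z_0$ from $Z_n$ in $Q$.
So $p$ disjoint paths from $Z_0$ to $Z_n$ in $Q$ would be the rails of a strip of size at most $df+1+b$, and Lemma \ref{strip} would give a reduction.

By Menger's theorem, some set $Z$ of fewer than $p$ vertices separates $Z_0$ from $Z_n$ in $Q$.
Let $J'$ be the component of $G^+-(Y\cup Z)$ containing $J_n$.
It avoids $Z_0$, so $J_n\subseteq J'\subseteq J_0$, and it has at most $\beta-1$ neighbors.
The sets $J'$ from the $m_{\beta-1}$ runs form a strictly decreasing chain, contrary to the choice of $\beta$.
$\Box$

\medskip
\noindent{\bf Claim 2:} If $R\subseteq V(G)$ and $\lvert R\rvert\geq3C(\lvert N(R)\rvert+1)$, then some set of at most $s$ vertices of $R$ induces a subgraph of $G^+$ of tree-width greater than $\tau$.

\medskip
\noindent{\bf Proof of Claim 2:}
By Lemma \ref{sparse}(2), there is $X_0\subseteq R$ with $\lvert X_0\rvert\leq\lvert R\rvert/(3C)$ such that all components of $G^+[R-X_0]$ have at most $s$ vertices.
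If the claim fails, then $G^+[R-X_0]$ has a rooted tree-decomposition of width at most $\tau$.

Let $X=X_0\cup N(R)$, and consider the connected subsets of $R-X_0$ with at least $h$ neighbors in $X$.
By Lemma \ref{sparse}(1), at most $\gamma\lvert X\rvert$ of them are pairwise disjoint.
By the Helly property of subtrees, some $\gamma\lvert X\rvert$ or fewer bags meet all of them.
Close the set of corresponding nodes under least common ancestors.
This gives at most $2\gamma\lvert X\rvert$ nodes, and each component of the rest of the tree is adjacent to at most two of them.
Let $X'$ be the union of $X$ and their bags.

Each component of $G^+[R-X']$ has tree-width at most $\tau$, and has at most $h+2(\tau+1)=b-\tau$ neighbors, all in $X'$.
So it has at most $f$ vertices by Claim 1.
By Lemma \ref{sunflower}, fewer than $n_1$ of these components share a neighborhood.
Lemma \ref{sparse}(1) now gives
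\[
\lvert R\rvert\leq\lvert X'\rvert+\gamma(\lvert X'\rvert+1)n_1f\leq C(\lvert X\rvert+1)\leq\tfrac23\lvert R\rvert,
\]
a contradiction.
$\Box$

\medskip
If $\lvert V(G)\rvert<3C$, then $D=V(G)$ and $S=\D'=\emptyset$ form a reduction, since a constant coloring is valid for any admissible instance.
So Claim 2 applies to $R=V(G)$.
By Theorem \ref{flat}, $G^+$ has a flat triple $(A,K,W)$ in which $\lvert A\rvert\leq a$ and $W$ is an $r$-wall with at most $s$ vertices.
Choose such a triple and a deep $r_1$-subwall $\sigma$ so that $R=\cl\sigma$ is as small as possible.
By (\ref{local}), $N(R)\subseteq A\cup(V(W)-V(\sigma))$, so $\lvert N(R)\rvert\leq s+a$.

\medskip
\noindent{\bf Claim 3:} $\lvert R\rvert<3C(s+a+1)$.

\medskip
\noindent{\bf Proof of Claim 3:}
Otherwise, Claim 2 and Theorem \ref{flat} give another such triple $(A',K',W')$ with $V(W')\subseteq R$.
Choose deep $r_1$-subwalls $\sigma_1,\dots,\sigma_{3a+2}$ of $W'$ with disjoint enlargements.
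Let $R_i=\cl{\sigma_i}$, taken with respect to the new triple.
By (\ref{local}), these sets are disjoint.

The graph $W-V(\sigma)$ is connected, has maximum degree at most $3$, and is disjoint from $W'$.
After deleting $A'$ it has at most $2a+1$ components.
Each of them lies in one component of $G^+-(A'\cup V(W'))$, and hence meets at most one $R_i$.
At most $a$ further sets $R_i$ meet $A$.
So some $R_i$ avoids $N(R)$.
It is connected and meets $R$, so it is contained in $R$.
It does not contain $V(W')$, so it is smaller than $R$, a contradiction.
$\Box$

\medskip
By Claim 3, $\lvert R\cup N(R)\rvert\leq\Delta$.
So Lemma \ref{wall} gives a $\Delta$-reduction, and this contradiction completes the proof.
\end{pf}

Theorem \ref{finite} follows from Lemmas \ref{whole} and \ref{exists}, since $(G,\emptyset)$ is admissible exactly when $G$ has no $\Gamma_{w,c}$-minor with $\lvert w\rvert=k+1$.

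\bigskip
\noindent{\bf Proof of Theorem \ref{main} and Corollary \ref{cor}.}
Let $k=\lambda(\C)$.
There are finitely many words of weight $k+1$, and $\Gamma_{w,c}$ is a subgraph of $\Gamma_{w,c+1}$.
So for some $c$, none of the graphs $\Gamma_{w,c}$ with $\lvert w\rvert=k+1$ is in $\C$.
As $\C$ is minor-closed, Theorem \ref{finite} gives $\chi_*(\C)\leq k$.
The reverse inequality was shown in the introduction.

For Statement 1 of the corollary, take the graphs $\Gamma_{w,c}$, $c\geq2$, for a word $w$ attaining $\lambda(\C)$.
They have tree-width $\lvert w\rvert-1$.
Statement 2 restates the theorem, because the set of weights of words $w$ for which all $\Gamma_{w,c}$ are $H$-minor free is closed downward.
\enspace\vrule height5pt depth0pt width5pt

\section{Concluding remarks} \label{sec:rem}

Corollary \ref{cor} reduces any question about the number of colors for an excluded minor to a question about the graphs $\Gamma_{w,c}$.
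For large $c$, a word of weight $t+1$ gives a $K_{t+1}$ subgraph, and a word of weight $s+2$ gives a $K_{s,t}$ subgraph.
So the two upper bounds of \cite{demw} quoted in the introduction follow.
Similarly, a word of weight $2d-1$ has at least $d$ letters, so its graph contains $\Gamma_{1^d,c}$, the closure of the complete $c$-ary tree with $d$ levels.
This yields the bound $2d-2$ for an excluded minor of connected tree-depth $d$, which is a weaker conjecture from \cite{nssw}.

Our proof gives an enormous value of $\eta$, and we have not tried to estimate it.

\begin{question}
For fixed $k$, does Theorem \ref{finite} hold with $\eta$ bounded by a polynomial in $c$?
\end{question}

Families closed under topological minors include the families of bounded maximum degree, so they have further obstructions.
For immersions, Liu \cite{l_imm} showed that graphs of bounded degree determine the answer up to an additive constant.
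It would be interesting to combine the two descriptions.

\begin{question}
Can the clustered chromatic number of every family closed under topological minors be expressed in terms of recursive constructions like $\Gamma_{w,c}$, applied to families of bounded maximum degree?
\end{question}

\begin{thebibliography}{99}

\bibitem{ast}
N. Alon, P. Seymour and R. Thomas, {\it A separator theorem for nonplanar graphs}, J. Amer. Math. Soc. 3 (1990), 801--808.

\bibitem{asdim}
M. Bonamy, N. Bousquet, L. Esperet, C. Groenland, C.-H. Liu, F. Pirot and A. Scott, {\it Asymptotic dimension of minor-closed families and Assouad--Nagata dimension of surfaces}, J. Eur. Math. Soc. 26 (2024), 3739--3791.

\bibitem{bdlm}
N. Brodskiy, J. Dydak, M. Levin and A. Mitra, {\it A Hurewicz theorem for the Assouad--Nagata dimension}, J. London Math. Soc. 77 (2008), 741--756.

\bibitem{demw}
V. Dujmovi\'c, L. Esperet, P. Morin and D. R. Wood, {\it Proof of the clustered Hadwiger conjecture}, arXiv:2306.06224.

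\bibitem{dn}
Z. Dvo\v{r}\'ak and S. Norin, {\it Islands in minor-closed classes. I. Bounded treewidth and separators}, arXiv:1710.02727.

\bibitem{ekkos}
K. Edwards, D. Y. Kang, J. Kim, S. Oum and P. Seymour, {\it A relative of Hadwiger's conjecture}, SIAM J. Discrete Math. 29 (2015), 2385--2388.

\bibitem{h}
H. Hadwiger, {\it \"Uber eine Klassifikation der Streckenkomplexe}, Vierteljschr. Naturforsch. Ges. Z\"urich 88 (1943), 133--142.

\bibitem{km}
K. Kawarabayashi and B. Mohar, {\it A relaxed Hadwiger's conjecture for list colorings}, J. Combin. Theory Ser. B 97 (2007), 647--651.

\bibitem{ktw}
K. Kawarabayashi, R. Thomas and P. Wollan, {\it A new proof of the flat wall theorem}, J. Combin. Theory Ser. B 129 (2018), 204--238.

\bibitem{kim}
E. J. Kim, A. Langer, C. Paul, F. Reidl, P. Rossmanith, I. Sau and S. Sikdar, {\it Linear kernels and single-exponential algorithms via protrusion decompositions}, ACM Trans. Algorithms 12 (2016), Article 21.

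\bibitem{lt}
R. J. Lipton and R. E. Tarjan, {\it Applications of a planar separator theorem}, SIAM J. Comput. 9 (1980), 615--627.

\bibitem{l_imm}
C.-H. Liu, {\it Immersion and clustered coloring}, J. Combin. Theory Ser. B 158 (2023), 252--282.

\bibitem{l_def}
C.-H. Liu, {\it Defective coloring is perfect for minors}, Combinatorica 44 (2024), 467--507.

\bibitem{lo}
C.-H. Liu and S. Oum, {\it Partitioning $H$-minor free graphs into three subgraphs with no large components}, J. Combin. Theory Ser. B 128 (2018), 114--133.

\bibitem{lw}
C.-H. Liu and D. R. Wood, {\it Clustered coloring of graphs excluding a subgraph and a minor}, arXiv:1905.09495.

\bibitem{mader}
W. Mader, {\it Homomorphieeigenschaften und mittlere Kantendichte von Graphen}, Math. Ann. 174 (1967), 265--268.

\bibitem{nssw}
S. Norin, A. Scott, P. Seymour and D. R. Wood, {\it Clustered colouring in minor-closed classes}, Combinatorica 39 (2019), 1387--1412.

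\bibitem{openai}
OpenAI, {\it A counterexample to Hadwiger's conjecture}, preprint (2026), github.com/openai/math.

\bibitem{rs5}
N. Robertson and P. D. Seymour, {\it Graph minors. V. Excluding a planar graph}, J. Combin. Theory Ser. B 41 (1986), 92--114.

\bibitem{rs13}
N. Robertson and P. D. Seymour, {\it Graph minors. XIII. The disjoint paths problem}, J. Combin. Theory Ser. B 63 (1995), 65--110.

\bibitem{thomassen}
C. Thomassen, {\it 2-linked graphs}, European J. Combin. 1 (1980), 371--378.

\bibitem{survey}
D. R. Wood, {\it Defective and clustered graph colouring}, Electron. J. Combin., Dynamic Survey DS23 (2018).

\end{thebibliography}
\end{document}
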